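\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{iprop}[ithm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{conventions}{Conventions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

\title{Unitary representations associated with equivariant gerbes and the Mickelsson--Faddeev extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
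\maketitle

\begin{abstract}
We construct quasi-invariant measures on gauge groups over closed manifolds of any dimension, and on groups of volume preserving and of symplectic diffeomorphisms. We deduce that the extension of such a group determined by an equivariant gerbe has a faithful unitary representation on a separable Hilbert space. In particular, the Mickelsson--Faddeev extension has one.
\end{abstract}

\section{Introduction}

A gerbe is an analogue, one degree higher, of a circle bundle. Its differential geometry and its equivariant version go back to Brylinski \cite{Bry}. An equivariant gerbe expresses the failure of a symmetry to act linearly. Over a point, it is a central extension of the group. Over the space $\A$ of connections on a principal bundle, acted on by the gauge group $\G$, it is a Hamiltonian anomaly \cite{CMM}. Such gerbes are classified by the next result, which allows infinite dimensional manifolds with partitions of unity.

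\begin{iprop}[Gomi \cite{Go}] \label{iprop:gomi}
Suppose that a Lie group acts freely on a manifold $X$, and that the quotient map is a smooth principal bundle. Then pull-back is a bijection from the isomorphism classes of gerbes over the quotient space to those of equivariant gerbes over $X$.
\end{iprop}

Thus the anomalies of the based gauge group correspond to the elements of $H^3(\A/\G,\Z)$. This paper answers the question which follows the classification: \emph{is there a Hilbert space on which the anomalous symmetry acts?}

To be precise, a $\G$-equivariant gerbe over a contractible space $X$ determines an extension
\begin{equation} \label{eq:ext}
1 \longrightarrow C(X,\T) \longrightarrow \widehat{\G} \longrightarrow \G \longrightarrow 1,
\end{equation}
where $\T$ is the unit circle, and we ask for a faithful unitary representation of $\widehat{\G}$. For chiral fermions on a closed $3$-manifold $M$, this is the extension found by Mickelsson \cite{Mi1} and Faddeev \cite{Fa}. When $\G=C^\infty(M,SU(n))$, its Lie algebra is described by the cocycle
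\begin{equation} \label{eq:MF}
c(\xi,\eta;A)=\frac{1}{24\pi^2}\int_M \tr\bigl(A\wedge(d\xi\wedge d\eta-d\eta\wedge d\xi)\bigr).
\end{equation}
It is the three dimensional counterpart of an affine Kac--Moody algebra.

The problem of representing it unitarily dates from the 1980s \cite{Mi2,MR,Pi}. Over the circle one can restrict a representation of a universal group of operators. Mickelsson and Rajeev \cite{MR} constructed the corresponding universal extension in higher dimensions, but Pickrell \cite{Pi} proved that it has no faithful unitary representation on a separable Hilbert space. To the best of our knowledge, the problem for the Mickelsson--Faddeev extension itself has remained open.

What is missing is a substitute for Haar measure. Let $\G$ be one of the following groups of diffeomorphisms of a closed manifold $N$:
\begin{itemize}
\item[(i)] the gauge group, or the based gauge group, of a principal bundle $P\to M$ with compact structure group, where $N=P$;
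\item[(ii)] the group preserving a volume form or a symplectic form on $N$;
\item[(iii)] the group of all diffeomorphisms of $N$.
\end{itemize}
We fix an integer $s\ge 2\dim N+4$, and write $\G^s$ for the corresponding group of maps of Sobolev class $H^s$. Our key theorem is the following.

\begin{ithm} \label{ithm:measure}
There is a Borel probability measure on $\G^s$ which is quasi-invariant and ergodic under left translation by $\G$.
\end{ithm}

Quasi-invariant measures are known for loop groups \cite{Dr,MM} and, by the work of Shavgulidze \cite{Sh}, in case (iii). We know of no earlier construction in case (ii), or for non-abelian gauge groups with $\dim M\ge 2$. White noise on the space of distributional connections is quasi-invariant in any dimension, and underlies the energy representation \cite{AH,GGV}. But it is carried by connections too rough for the Dirac operator and its gerbe to be defined in the usual way.

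We take from Shavgulidze the strategy of finding a chart in which translations are smoothing perturbations of the identity. Our chart is, in essence, the product $g^{-1}\cdot g$ with the multiplication replaced by Bony's paraproduct \cite{Bo}. It is akin to the ``good unknown'' of Alinhac \cite{Al}.

Theorem \ref{ithm:measure} leads to the answer to our question.

\begin{ithm} \label{ithm:gerbe}
Let $\G^s$ act continuously on a contractible Polish space $X$, and let $\widehat{\G}$ be the extension (\ref{eq:ext}) determined by a $\G^s$-equivariant gerbe over $X$. Each $x\in X$ gives a continuous unitary representation $\pi_x$ of $\widehat{\G}$ on a separable Hilbert space, with the following properties.

(a) If $\{x_j\}$ is a dense sequence in $X$, then $\bigoplus_j\pi_{x_j}$ is faithful.

(b) If the stabilizer of $x$ in $\G^s$ has finite order $q$, then $\pi_x$ is a direct sum of at most $q$ irreducible representations.

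(c) If $x$ and $y$ have distinct images in $X/\G^s$, then $\pi_x$ and $\pi_y$ are disjoint.
\end{ithm}

For gauge groups, we take $X$ to be the space $\A$ of connections of class $H^{s-1}$.

\begin{ithm} \label{ithm:MF}
(a) Over any closed spin manifold of odd dimension, the Mickelsson--Faddeev group has a faithful continuous unitary representation on a separable Hilbert space.

(b) Let $M$ be a closed oriented $3$-manifold, and $k$ an integer. The extension of $C^\infty(M,\mathfrak{su}(n))$ by $C^\infty(\A,i\R)$ with cocycle $kc$ has a faithful representation by essentially skew-adjoint operators on a common invariant dense subspace of a separable Hilbert space.
\end{ithm}

Two limitations should be noted. First, the abelian ideal consists of functions defined on the connections of one fixed Sobolev class, which can be taken as high as we please. It contains all the smeared fields $A\mapsto\int_M\tr(A\wedge\alpha)$, and hence the values of (\ref{eq:MF}). Second, we construct no Hamiltonian, and claim nothing about positivity of the energy.

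\bigskip

The paper is arranged in the following way. Section \ref{sec:groups} collects facts on groups of Sobolev class and on Gaussian measures. In Section \ref{sec:key} we prove Theorem \ref{ithm:measure} (Theorem \ref{thm:measure}). Section \ref{sec:circle} associates operators to a circle bundle with connection over a gauge group. Section \ref{sec:gerbe} treats equivariant gerbes and proves Theorem \ref{ithm:gerbe}. In Section \ref{sec:MF} we prove Theorem \ref{ithm:MF}.

\begin{conventions}
We put $d=\dim N\ge1$ and $r=d+1$. We fix an embedding $\iota:N\to\R^m$, and regard maps $N\to N$ and vector fields as $\R^m$-valued functions. Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta\ge0$ is the Laplacian of $N$, acting componentwise. The norm of $H^t$ is $\|u\|_t=\|\Lambda^tu\|_{L^2}$, and $\|u\|_\infty$ is the supremum norm.

Measures are Borel measures. A measure is \emph{quasi-invariant} under a group if the group preserves its null sets. It is \emph{ergodic} if every set which is invariant modulo null sets is null or conull. Circle bundles are identified with Hermitian line bundles.
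\end{conventions}

\section{Groups of Sobolev class}
\label{sec:groups}

\subsection{Admissible groups}

Let $\D^s$ be the group of diffeomorphisms of $N$ of class $H^s$. It is a topological group and a separable Hilbert manifold. Right translations are smooth, and composition $\D^{s+k}\times\D^s\to\D^s$ is of class $C^k$ for each $k$. For these facts see \cite{EM}.

\begin{dfn}
A subgroup $\G^s\subset\D^s$ is \emph{admissible} if it is a smooth submanifold, and there is a projection $\Pi$ of $H^s(TN)$ onto $T_e\G^s$ which is bounded on $H^t(TN)$ for every real $t\ge s$. We write $\G$ for the subgroup of smooth elements, with the $C^\infty$ topology, and put $E^t=\Pi H^t(TN)$.
\end{dfn}

\begin{lem}
The groups in (i), (ii) and (iii) are admissible.
\end{lem}

\begin{proof}
In case (iii) take $\Pi=\id$. In case (ii), let $\omega$ be the given form. By Ebin and Marsden \cite[Section 4]{EM}, $\G^s$ is a smooth submanifold, and $T_e\G^s$ consists of the vector fields whose contraction with $\omega$ is closed. Contraction identifies vector fields with $(d-1)$-forms or with $1$-forms. We let $\Pi$ correspond to the Hodge projection onto closed forms.

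In case (i), give $P$ the metric defined by a metric on $M$, a connection, and a bi-invariant metric on the structure group. The fibers are totally geodesic. Hence the chart $\xi\mapsto\exp\circ\,\xi$ of $\D^s$ identifies the small invariant vertical vector fields with the gauge transformations near $e$. By right translation, $\G^s$ is a submanifold, and its smooth structure is the usual one. We let $\Pi$ be vertical projection followed by averaging over the structure group. For the based group, we further subtract a smooth invariant vertical extension of the value on the base fiber, chosen to depend linearly on that value.
\end{proof}

From now on $\G^s$ is an admissible group.

\subsection{Gaussian measures}

Put $H=E^{s+r/2}$ and $E'=E^{s+1/4}$. By Weyl's law, the inclusion $H\to E'$ is Hilbert--Schmidt, the inclusion $E'\to E^s$ is compact, and the inclusion $E^{s+r}\to E^s$ is of trace class. All of them have dense image. So there is a centered Gaussian measure $\gamma$ on $E^s$ with Cameron--Martin space $H$. It is positive on non-empty open sets, and $\gamma(E')=1$. The inner product of $H$ extends to a continuous pairing of $E^{s+r}$ with $E^s$.

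We use the following special case of the change of variables theorem for Gaussian measures.

\begin{prop}[Kuo \cite{Ku}, Ramer \cite{Ra}] \label{prop:ramer}
Let $O\subset E^s$ be open, and $K:O\to E^{s+r}$ a smooth map such that $\id+K$ is a diffeomorphism of $O$ onto an open subset of $E^s$. For every Borel set $B\subset O$ we have
\[
\gamma((\id+K)B)=\int_B \bigl|\det(1+DK(x))\bigr|\,
e^{-\langle K(x),x\rangle_H-\frac12\|K(x)\|_H^2}\,d\gamma(x),
\]
where $\det$ is the Fredholm determinant.
\end{prop}

The density is positive, and it depends smoothly on $x$, $K(x)$ and $DK(x)$.

\section{Key theorem}
\label{sec:key}

\subsection{The paraproduct}

We need a weak form of the paralinearization theorem of \cite{Bo}. As we can afford to lose derivatives, we prove it directly on $N$.

For $j\ge0$ let $S_j$ be the spectral projection of $\Lambda$ for the interval $[1,2^j]$. Put $\Delta_0=S_0$, and $\Delta_j=S_j-S_{j-1}$ for $j\ge1$. The embeddings $H^{k+d}\subset C^k$ give, for $t\ge d$,
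\begin{equation} \label{eq:S}
\begin{gathered}
\|u-S_ju\|_0\le 2^{-jt}\|u\|_t,\qquad
\|u-S_ju\|_\infty\le C2^{-j(t-d)}\|u\|_t,\\
\|S_ju\|_{C^k}\le C_k2^{jk}\|u\|_t,\qquad
\|\Delta_ju\|_{C^k}\le C_k2^{jk}2^{-j(t-d)}\|u\|_t.
\end{gathered}
\end{equation}
Put $\beta=2s-d-1$. Since $s\ge2d+4$, we have $\beta>s+r+1$.

\begin{dfn}
A sequence $(w_l)_{l\ge0}$ of functions on $N$ is \emph{small} if $\|w_l\|_0\le C2^{-l\beta}$. It is \emph{slow} if $\|w_l\|_{C^k}\le C_k2^{lk}$ for every $k\ge0$. We write $w_l\approx w'_l$ if the difference is the sum of a small sequence and a slow sequence. A single function is regarded as a constant sequence.
\end{dfn}

By the Leibniz rule, products of slow sequences are slow. By the chain rule, the composite of a slow sequence with a fixed compactly supported smooth function is slow. For $b\in H^{s-1}$ and $u\in H^s$, it follows from (\ref{eq:S}) that $S_lb$ and $S_lu$ are slow, and that
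\begin{equation} \label{eq:small}
|b-S_lb|\,|u-S_lu| \quad\text{and}\quad |u-S_lu|^2 \quad\text{are small.}
\end{equation}

\begin{lem} \label{lem:regular}
If a function $w$ satisfies $w\approx0$, then $w\in H^t$ for each $0\le t<\beta$. Its norm is bounded in terms of $t$, the constant $C$ and one of the constants $C_k$.
\end{lem}

\begin{proof}
Choose $\theta<1$ with $\theta\beta>t$, and $k$ with $(1-\theta)k>t$. For all $j$ and $l$,
\[
\|\Delta_jw\|_0\le C2^{-l\beta}+C'C_k2^{(l-j)k}.
\]
Taking $l=\lfloor\theta j\rfloor$, we see that $2^{jt}\|\Delta_jw\|_0$ decays geometrically.
\end{proof}

For a matrix valued function $b$ and a vector valued function $u$, we define
\[
T_bu=\sum_{j\ge0}(\Delta_jb)(u-S_ju).
\]

\begin{lem} \label{lem:para}
The map $(b,u)\mapsto T_bu$ is bounded and bilinear from $H^{s-1}\times H^s$ to $H^s$. Moreover $T_bu\approx b\,(u-S_lu)$.
\end{lem}

\begin{proof}
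Recall the product estimate $\|vw\|_s\le C(\|v\|_\infty\|w\|_s+\|v\|_s\|w\|_\infty)$. Together with (\ref{eq:S}) and $\|\Delta_jb\|_s\le2^j\|b\|_{s-1}$, it bounds the $H^s$ norm of the $j$th term by $C2^{-j(s-1-d)}\|b\|_{s-1}\|u\|_s$. This proves the first assertion.

For the second, write
\[
T_bu=(S_lb)(u-S_lu)+\sum_{j\le l}(\Delta_jb)(S_lu-S_ju)+\sum_{j>l}(\Delta_jb)(u-S_ju).
\]
By (\ref{eq:S}), the first sum is slow and the second sum is small. By (\ref{eq:small}), we may replace $S_lb$ by $b$ in the remaining term.
\end{proof}

\subsection{A chart on the group}

For $y\in N$, let $\tau(y)$ be the orthogonal projection of $\R^m$ onto $T_yN$. For $g\in\D^s$ we define a matrix valued function $a(g)$ by
\[
a(g)(y)=(dg_y)^{-1}\circ\tau(g(y)):\ \R^m\longrightarrow T_yN\subset\R^m .
\]
It is a smooth function of the $1$-jet of $g$, so $a:\D^s\to H^{s-1}$ is smooth. Note that $a(e)=\tau$. By Lemma \ref{lem:para}, we have a smooth map
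\[
\Psi:\D^s\longrightarrow H^s(N,\R^m),\qquad
\Psi(g)=\tau\cdot(g-\iota)+T_{a(g)-\tau}(g-\iota).
\]

\begin{lem} \label{lem:Psi}
If $h$ is a smooth diffeomorphism and $g\in\D^s$, then $\Psi(hg)-\Psi(g)\in H^{s+r+1}$. Its norm is locally bounded in $(h,g)$, where $h$ carries the $C^\infty$ topology.
\end{lem}

\begin{proof}
The sequence $\tau\cdot(S_lg-\iota)$ is slow, and $\iota-S_l\iota$ is small. So Lemma \ref{lem:para} gives, for every $g\in\D^s$,
\begin{equation} \label{eq:Psi}
\Psi(g)\approx a(g)(g-S_lg).
\end{equation}

Extend $h$ to a compactly supported smooth map $\tilde h:\R^m\to\R^m$ which, near $N$, is the nearest point projection followed by $h$. Its derivative at $y\in N$ is $\tilde h'(y)=dh_y\circ\tau(y)$. Put $b=a(hg)$. The chain rule gives
\[
b\cdot\tilde h'(g)=a(g).
\]
Now we compute:
\begin{align*}
\Psi(hg)&\approx(S_lb)\bigl(\tilde h(g)-S_l(hg)\bigr)\\
&\approx(S_lb)\bigl(\tilde h(g)-\tilde h(S_lg)\bigr)\\
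&\approx(S_lb)\,\tilde h'(g)\,(g-S_lg)\\
&\approx a(g)(g-S_lg)\approx\Psi(g).
\end{align*}
The first line uses (\ref{eq:Psi}) and (\ref{eq:small}). The second holds because $S_lb$, $S_l(hg)$ and $\tilde h(S_lg)$ are slow. The third follows from Taylor's formula, whose remainder is at most $C|g-S_lg|^2$. The fourth uses (\ref{eq:small}) and (\ref{eq:Psi}) again.

Lemma \ref{lem:regular} now applies, since $s+r+1<\beta$. Each constant involved is bounded in terms of $\|g\|_s$, $\|hg\|_s$, $\|a(g)\|_{s-1}$, $\|a(hg)\|_{s-1}$ and finitely many derivatives of $h$. These quantities are locally bounded.
\end{proof}

The next lemma turns this bound into smoothness.

\begin{lem} \label{lem:interp}
Let $O$ be an open subset of a Banach space, and $K:O\to H^s$ a smooth map which is locally bounded as a map to $H^{s+r+1}$. Then $K:O\to H^{s+r}$ is smooth.

Suppose further that $K$ depends on a parameter in a topological space, that the bound is locally uniform, and that $K$ and its derivatives are jointly continuous with values in $H^s$. Then they are jointly continuous with values in $H^{s+r}$.
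\end{lem}

\begin{proof}
Fix $k$, and choose $p>k$ with $(r+1)(1-k/p)>r$. Every point is the center of a ball on which
\[
\|\Delta_jK\|_s\le C2^{-j(r+1)},\qquad \|D^p\Delta_jK\|_s\le C
\]
for all $j$. Apply the Landau--Kolmogorov inequality on line segments, and polarize. On the ball of half the radius we obtain
\[
\|D^i\Delta_jK\|_{s+r}\le 2^{jr}\|D^i\Delta_jK\|_s\le C'2^{jr}2^{-j(r+1)(1-i/p)}
\qquad(0\le i\le k).
\]
So the series $\sum_jD^i\Delta_jK$ converges uniformly with values in $H^{s+r}$, and locally uniformly in the parameter. Both assertions follow.
\end{proof}

Define $\Phi:\G^s\to E^s$ by $\Phi(g)=\Pi(\tau\cdot\Psi(g))$. The second term of $\Psi$ is bilinear in two quantities which vanish at $e$. Hence $\Phi(e)=0$ and $d\Phi_e=\id$. By the inverse function theorem, $\Phi$ maps an open neighborhood $U$ of $e$ diffeomorphically onto an open set $V\subset E^s$. We restrict $\Phi$ to $U$.

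\begin{prop} \label{prop:chart}
For $h\in\G$ and $x\in\Phi(U\cap h^{-1}U)$, put
\[
K_h(x)=\Phi(h\,\Phi^{-1}(x))-x.
\]
Then $K_h$ is a smooth map to $E^{s+r}$. This map and its derivatives are jointly continuous in $(h,x)$. For a smooth family $h_t\in\G$, $t\in\R$, the map $(t,x)\mapsto K_{h_t}(x)\in E^{s+r}$ is smooth.
\end{prop}

\begin{proof}
With values in $E^s$, these assertions follow from the properties of composition recalled in Section \ref{sec:groups}. For $g=\Phi^{-1}(x)$ we have $K_h(x)=\Pi\tau(\Psi(hg)-\Psi(g))$, which is locally bounded in $H^{s+r+1}$ by Lemma \ref{lem:Psi}. Apply Lemma \ref{lem:interp}, with variable $x$ or $(t,x)$.
\end{proof}

\subsection{The measure}

For $h\in\G$ we have a chart $\Phi_h:hU\to V$, given by $\Phi_h(g)=\Phi(h^{-1}g)$. These charts cover the $\G$-invariant open set $W=\G U$, which is all of $\G^s$ when $\G$ is dense. The transition maps have the form $\id+K_h$. In particular, the condition $\Phi_h(g)\in E'$ does not depend on the chart. It defines a $\G$-invariant Borel set $W'\subset W$.

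\begin{thm} \label{thm:measure}
There are a probability measure $\mu$ on $\G^s$ with $\mu(W')=1$, and a continuous function $\rho:\G\times W\to(0,\infty)$, such that the following hold.

(a) For all $h\in\G$ and all Borel functions $f\ge0$,
\begin{equation} \label{eq:qi}
\int f(hg)\rho(h,g)\,d\mu(g)=\int f\,d\mu .
\end{equation}

(b) For a smooth family $h_t\in\G$, the function $\rho(h_t,g)$ is smooth in $(t,g)$.

(c) The measure $\mu$ is ergodic under $\G$.
\end{thm}

\begin{proof}
Let $\gamma_h$ be the measure on $hU$ which corresponds to $\gamma|_V$ under $\Phi_h$. By Proposition \ref{prop:chart} and Proposition \ref{prop:ramer}, any two of these measures differ on their common domain by a smooth positive density.

As a separable Hilbert manifold, $W$ has a countable, locally finite, smooth partition of unity $\{\chi_j\}$ with $\chi_j$ supported in some $h_jU$. Normalize $\sum_j2^{-j}\chi_j\gamma_{h_j}$ to a probability measure $\mu_0$. On every $hU$ it has a smooth positive density with respect to $\gamma_h$. Since $h$ carries $\gamma_{h'}$ to $\gamma_{hh'}$, there is a smooth positive function $\rho(h,\cdot)$ for which $\mu_0$ satisfies (\ref{eq:qi}). This function is unique, because $\mu_0$ is positive on non-empty open subsets of $W$. Uniqueness gives
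\begin{equation} \label{eq:cocycle}
\rho(hh',g)=\rho(h,h'g)\rho(h',g).
\end{equation}

To study $\rho$ near $(h_0,g_0)$, choose $h'$ with $g_0\in h'U$. In the charts $\Phi_{h'}$ and $\Phi_{h_0h'}$, translation by $h$ is $\id+K_{(h_0h')^{-1}hh'}$. So the continuity of $\rho$ and (b) follow from Proposition \ref{prop:chart} and the formula in Proposition \ref{prop:ramer}.

It remains to achieve (c). Let $\Gamma$ be a countable dense subgroup of $\G$. The ergodic decomposition theorem \cite{GS} says that a probability measure on a standard Borel space, quasi-invariant under a countable group, is an average of ergodic probability measures with the same Radon--Nikodym cocycle. Almost every component of $\mu_0$ gives measure one to $W'$. Let $\mu$ be such a component. It is ergodic under $\Gamma$, and satisfies (\ref{eq:qi}) for $h\in\Gamma$.

For $h\in\G$, approximate $h$ by elements of $\Gamma$. Fatou's lemma gives
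\[
\int f(hg)\rho(h,g)\,d\mu(g)\le\int f\,d\mu
\]
for bounded continuous $f\ge0$. This is an inequality between finite measures on a metrizable space, so it holds for all Borel $f\ge0$. Apply it to $h^{-1}$ and the function $g\mapsto f(hg)\rho(h,g)$. By (\ref{eq:cocycle}), we get the opposite inequality. Hence (a) holds, and (c) follows from the ergodicity under $\Gamma$.
\end{proof}

\begin{cor} \label{cor:nu}
Let $\G^s$ act continuously on a Polish space $Z$, and let $\lambda$ be a probability measure on $Z$. Then the image $\nu$ of $\mu\times\lambda$ under the action is quasi-invariant under $\G$, and $h\mapsto h_*\nu$ is continuous in total variation. The measures $\nu$ and $\lambda$ agree on $\G^s$-invariant Borel sets.
\end{cor}

\begin{proof}
The measure $h_*\nu$ is the image of $h_*\mu\times\lambda$. We have $h_*\mu=\rho(h^{-1},\cdot)\mu$, and this is continuous in total variation by Scheff\'e's lemma. The last assertion is clear.
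\end{proof}

\begin{rem}
Let $\G$ be a gauge group, and $Z$ the space of connections of class $H^t$, where $t$ is an integer with $\frac12\dim M<t\le s-\dim M$. Take for $\lambda$ a Gaussian measure whose Cameron--Martin space consists of the $H^s$ forms. For a smooth form $\alpha$ we have $g\cdot A+\alpha=g\cdot(A+\mathrm{Ad}_{g^{-1}}\alpha)$, and $\mathrm{Ad}_{g^{-1}}\alpha\in H^s$. By the Cameron--Martin theorem and Fubini's theorem, $\nu$ is quasi-invariant under translation by $\alpha$. Thus, for every finite $k$, the space of $C^k$ connections carries a probability measure which is quasi-invariant under both smooth gauge transformations and smooth translations.
\end{rem}

\section{Circle bundles with connection}
\label{sec:circle}

In this section $\G$ is a gauge group, with Lie algebra $\g$. For $\xi\in\g$, let $\hat\xi$ be the vector field on $\G^s$ whose flow is $g\mapsto\exp(t\xi)g$. We have $[\hat\xi,\hat\eta]=-\widehat{[\xi,\eta]}$.

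\begin{prop} \label{prop:operators}
Let $L$ be a smooth Hermitian line bundle over $\G^s$, and $\nabla$ a unitary connection with curvature $R$. There are a dense subspace $\cS\subset L^2(\mu;L)$ and operators $J(\xi):\cS\to\cS$, linear in $\xi\in\g$, such that the following hold.

(a) Multiplication by any $f\in C^\infty(\G^s,i\R)$ preserves $\cS$, and $J(\xi)+f$ is essentially skew-adjoint on $\cS$.

(b) On $\cS$ we have
\[
[J(\xi),f]=-\hat\xi f,\qquad
[J(\xi),J(\eta)]=J([\xi,\eta])+R(\hat\xi,\hat\eta).
\]
\end{prop}

\begin{proof}
Call $\varphi\in C^\infty(E')$ a \emph{test function} if it is bounded together with all its derivatives, its support is bounded in $E'$, and the closure of its support in $E^s$ is contained in $V$. This closure is compact. Examples are products of suitable bump functions of $\|x\|_{s+1/4}^2$ and of $\|x-x_0\|_s^2$.

The charts $\Phi_h$ make $W'$ a smooth manifold modeled on $E'$. Let $\cS$ be spanned by the sections $(\varphi\circ\Phi_h)\,\psi_0$ over $W'$, extended by zero outside $hU$. Here $\varphi$ is a test function, $h\in\G$, and $\psi_0$ is a smooth section of $L$ over $W$. By compactness these sections are bounded. The space $\cS$ is preserved by multiplication by smooth functions on $W$.

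We show that $\cS$ is dense. If $\psi$ is orthogonal to $\cS$, then each complex measure $\langle\psi,(\varphi\circ\Phi_h)\psi_0\rangle\mu$ has compact support and annihilates all smooth functions. It vanishes by the Stone--Weierstrass theorem. Countably many of the spanning sections have no common zero on $W'$, so $\psi=0$.

Put $\delta_\xi(g)=\partial_t\rho(\exp(t\xi),g)|_{t=0}$, which is a smooth real function on $W$. We define
\[
J(\xi)=-\nabla_{\hat\xi}-\tfrac12\delta_\xi .
\]
By Proposition \ref{prop:chart}, the vector field $\hat\xi$ is represented in the chart $\Phi_h$ by a smooth map $\zeta:V\to E^{s+r}\subset E'$. Each derivative of $\zeta$ is bounded on compact subsets of $V$. So $x\mapsto D\varphi(x)\zeta(x)$ is again a test function, and $J(\xi)$ preserves $\cS$.

Lift the flow of $\hat\xi$ to a smooth flow $\ell_t$ of unitary automorphisms of $L$, by transporting with the derivative $\nabla_{\hat\xi}-f$. Put
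\[
(\mathsf U_t\psi)(g)=\rho(\exp(-t\xi),g)^{1/2}\,\ell_t\,\psi(\exp(-t\xi)g).
\]
By (\ref{eq:qi}) and (\ref{eq:cocycle}), this is a one-parameter unitary group. For bounded continuous $\psi$, the sections $\mathsf U_t\psi$ have constant $L^2$ norm and converge pointwise to $\psi$ as $t\to0$. Hence they converge in $L^2$, and the group is strongly continuous. It preserves $\cS$, since
\[
\mathsf U_t\bigl((\varphi\circ\Phi_h)\psi_0\bigr)=(\varphi\circ\Phi_{\exp(t\xi)h})\,\mathsf U_t\psi_0 .
\]
For $\psi\in\cS$ we have
\[
\mathsf U_t\psi-\psi=\int_0^t\mathsf U_{t'}(J(\xi)+f)\psi\,dt'
\]
pointwise on $W'$, and hence in $L^2$. So $J(\xi)+f$ is the restriction of the generator to $\cS$; in particular it is well defined on $L^2$ classes. A dense invariant subspace of the domain of the generator is a core \cite[Section VIII.4]{RS}. This proves (a).

The first relation in (b) is the Leibniz rule. By the definition of curvature, the operator
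\[
[J(\xi),J(\eta)]-J([\xi,\eta])-R(\hat\xi,\hat\eta)
\]
is multiplication by a real function. It is also skew-symmetric on $\cS$, so it vanishes. The same argument, applied to $J(t\xi+\eta)-tJ(\xi)-J(\eta)$, proves that $J$ is linear.
\end{proof}

\section{Equivariant gerbes}
\label{sec:gerbe}

Let $\G^s$ be any admissible group, acting continuously on a contractible Polish space $X$. Every gerbe over $X$ is trivial. After a trivialization is chosen, an equivariant gerbe amounts to a continuous Hermitian line bundle $L$ over $\G^s\times X$ with a continuous, associative, unitary product
\[
L_{(h,gx)}\otimes L_{(g,x)}\longrightarrow L_{(hg,x)} .
\]
We use this description throughout.

\begin{dfn}
(a) The group $\widehat\G$ consists of the pairs $(h,\sigma)$, where $h\in\G$ and $\sigma$ is a continuous section of norm one of $L|_{\{h\}\times X}$. The product is
\[
(h,\sigma)(h',\sigma')=\bigl(hh',\ x\mapsto\sigma(h'x)\sigma'(x)\bigr).
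\]

(b) A unitary representation $\pi$ of $\widehat\G$ is \emph{continuous} if $\pi(h_j,\sigma_j)\to\pi(h,\sigma)$ strongly for every sequence with $h_j\to h$ in $\G$ and $\sigma_j(x)\to\sigma(x)$ in $L$ for each $x$.

(c) Let $p:Z\to X$ be a continuous equivariant map of Polish $\G^s$-spaces. A \emph{module} over $Z$ is a locally trivial bundle $\F$ of separable Hilbert spaces with a continuous, associative, unitary action $L_{(g,p(z))}\otimes\F_z\to\F_{gz}$.
\end{dfn}

Line bundles over $X$ are trivial, so $\widehat\G$ fits into the exact sequence (\ref{eq:ext}).

\begin{prop} \label{prop:module}
Let $\F$ be a module over $Z$, and $\nu$ a measure as in Corollary \ref{cor:nu}. Then $\widehat\G$ has a continuous unitary representation $\pi$ on the separable Hilbert space $L^2(\nu;\F)$, determined by
\[
(\pi(h,\sigma)^{-1}\psi)(z)=\rho^\nu_h(z)^{1/2}\,\sigma(p(z))^{-1}\psi(hz),
\qquad \rho^\nu_h=\frac{d(h^{-1})_*\nu}{d\nu}.
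\]
\end{prop}

\begin{proof}
The operators are unitary by the definition of $\rho^\nu_h$. They form a representation by the chain rule and associativity.

Let $(h_j,\sigma_j)$ converge to $(h,\sigma)$, and let $\psi$ be bounded and continuous. The sections $\sigma_j(p(z))^{-1}\psi(h_jz)$ converge pointwise and boundedly. By Corollary \ref{cor:nu}, $\rho^\nu_{h_j}\to\rho^\nu_h$ in $L^1(\nu)$, so the square roots converge in $L^2(\nu)$. Hence $\pi(h_j,\sigma_j)^{-1}\psi\to\pi(h,\sigma)^{-1}\psi$ in $L^2$. Such $\psi$ are dense, and inversion is strongly continuous on the unitary group.
\end{proof}

For $x\in X$, take $Z=\G^s$, $p(g)=gx$ and $\F_g=L_{(g,x)}$. Let $\lambda$ be the point mass at $e$, so that $\nu=\mu$. We denote the resulting representation by $\pi_x$.

\begin{proof}[Proof of Theorem \ref{ithm:gerbe}]
(a) Suppose that $(h,\sigma)$ acts trivially in every $\pi_{x_j}$. Then it commutes with multiplication by all bounded Borel functions on $\G^s$. So $hg=g$ for almost all $g$, and $h=e$. Thus $\sigma\in C(X,\T)$, and it acts in $\pi_{x_j}$ as multiplication by $\sigma(gx_j)$. By continuity, $\sigma(gx_j)=1$ for all $j$ and all $g$ in the support of $\mu$. For one such $g$, the points $gx_j$ are dense. Hence $\sigma=1$.

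(b) For a Borel set $B\subset X$, let $\mathsf E(B)$ be multiplication by the indicator function of $\{g\mid gx\in B\}$. The linear span of $C(X,\T)$ is the algebra of all bounded continuous functions. So the projection valued measure $\mathsf E$ is determined by $\pi_x$, and it preserves every closed invariant subspace. Its measure class is that of $\nu_x=p_*\mu$, which is quasi-invariant and ergodic.

We have $\pi_x(h,\sigma)\mathsf E(B)\pi_x(h,\sigma)^{-1}=\mathsf E(hB)$. Therefore, on a non-zero closed invariant subspace, the measure class of $\mathsf E$ is $\G$-invariant and absolutely continuous with respect to $\nu_x$. By ergodicity it is the class of $\nu_x$. Consequently, if there are $q'$ mutually orthogonal non-zero closed invariant subspaces, then $\mathsf E$ has spectral multiplicity at least $q'$.

On the other hand, the stabilizer of $x$ acts freely on $\G^s$ from the right. The translates of a Borel fundamental domain divide $\G^s$ into $q$ Borel sets. On each of them $p$ is injective, and hence a Borel isomorphism onto its image. So the multiplicity of $\mathsf E$ is at most $q$. Thus $q'\le q$, which proves (b).

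(c) Orbits of continuous actions of Polish groups on Polish spaces are Borel sets. The measures $\nu_x$ and $\nu_y$ are carried by different orbits, so they are mutually singular. An intertwiner from $\pi_x$ to $\pi_y$ intertwines the two projection valued measures, and therefore vanishes.
\end{proof}

\begin{rem}
Let $\G$ be a based gauge group over a connected manifold, and $X=\A$. The action is free, and Proposition \ref{iprop:gomi} identifies the smooth equivariant gerbes with the gerbes over $\A/\G^s$. Choose one connection in each orbit. Then every gerbe over the quotient space yields a family of pairwise inequivalent irreducible unitary representations of its extension, indexed by the points of the quotient space.
\end{rem}

\begin{rem}
If $X$ is a point, then an equivariant gerbe is a locally trivial central extension of $\G^s$ by $\T$. Theorem \ref{ithm:gerbe} says that its restriction to $\G$ has a faithful continuous unitary representation. This includes the groups in case (ii).
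\end{rem}

\section{The Mickelsson--Faddeev extension}
\label{sec:MF}

\subsection{The group}

Let $M$ be a closed spin manifold of odd dimension, $P\to M$ a principal bundle with compact structure group, and $\A$ the space of connections of class $H^{s-1}$. Fix a finite dimensional unitary representation of the structure group, and let $D_A$ be the coupled Dirac operator.

Carey, Mickelsson and Murray \cite{CMM} describe the anomaly by the following gerbe. To a connection $A$ and two real numbers outside the spectrum of $D_A$, it assigns the top exterior power of the sum of the eigenspaces between the two numbers. The construction uses two properties: $D_A$ is a norm continuous family of bounded self-adjoint perturbations of a self-adjoint operator with compact resolvent, and $gD_Ag^{-1}=D_{g\cdot A}$. Both hold for $A\in\A$ and $g\in\G^s$. So we have a $\G^s$-equivariant gerbe over $\A$. The \emph{Mickelsson--Faddeev group} is the associated extension $\widehat\G$.

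Theorem \ref{ithm:MF} (a) is now a special case of Theorem \ref{ithm:gerbe} (a). If the structure group is semisimple, then irreducible connections have finite stabilizers, and Theorem \ref{ithm:gerbe} (b) provides irreducible representations.

\begin{rem}
The fermionic Fock spaces form a module over this gerbe \cite{CMM}. By Proposition \ref{prop:module}, the action of $\widehat\G$ on sections of the Fock bundle becomes a continuous unitary representation. The distribution of the gauge orbits can be prescribed through the choice of $\lambda$.
\end{rem}

\subsection{The Lie algebra}

Let $M$ be a closed oriented $3$-manifold, $\G^s=H^s(M,SU(n))$ and $\g=C^\infty(M,\mathfrak{su}(n))$. The action on $\A$ is $g\cdot A=gAg^{-1}-dg\,g^{-1}$. For $f\in C^\infty(\A,i\R)$, put $(\xi\cdot f)(A)=\partial_tf(\exp(-t\xi)\cdot A)|_{t=0}$. The Lie algebra in Theorem \ref{ithm:MF} (b) is $\g\oplus C^\infty(\A,i\R)$, with bracket
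\[
[(\xi,f),(\eta,f')]=\bigl([\xi,\eta],\ \xi\cdot f'-\eta\cdot f+kc(\xi,\eta;\cdot)\bigr).
\]

For a smooth connection $A_0$, we define a smooth $i\R$-valued $2$-form on $\G^s$ by
\[
\Omega_g(\xi g,\eta g)=c(\xi,\eta;g\cdot A_0),\qquad \xi,\eta\in H^s(M,\mathfrak{su}(n)).
\]
The next lemma is a version of the classical descent computation \cite{Fa,Mi2}. We include a proof in order to obtain the cocycle (\ref{eq:MF}) exactly.

\begin{lem} \label{lem:periods}
The form $\Omega$ is closed, and its periods lie in $2\pi i\Z$.
\end{lem}

\begin{proof}
For connection forms $B_0$ and $B_1$ on a trivial bundle, put
\[
Q(B_0,B_1)=3\int_0^1\tr\bigl((B_1-B_0)F_t^2\bigr)dt,
\]
where $F_t$ is the curvature of $(1-t)B_0+tB_1$. This Chern--Simons form is unchanged when one gauge transformation is applied to both arguments. Also $Q(B_0,B_1)+Q(B_1,B_2)-Q(B_0,B_2)$ is exact.

Consider a smooth map from a finite dimensional manifold $\Sigma$ to $\G^s$. It defines a map $g:M\times\Sigma\to SU(n)$ of class at least $C^4$. Write the exterior derivative as $d_M+d_\Sigma$, and put
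\[
A=gA_0g^{-1}-d_Mg\,g^{-1},\qquad v=d_\Sigma g\,g^{-1},\qquad \vartheta=d_Mg\,g^{-1}+v .
\]
The connection $A-v$ is the gauge transform of $A_0$ by $g$ on $M\times\Sigma$. So its curvature has bidegree $(2,0)$. Since $d_\Sigma v=v^2$, the curvature of $-v$ is $-d_Mv$. Along the segment from $-v$ to $A-v$, the curvature is therefore $-(1-t)d_Mv$ plus a form of bidegree $(2,0)$. Hence the $(3,2)$-component of $Q(-v,A-v)$ is $\tr(A\,d_Mv\,d_Mv)$, and the pull-back of $\Omega$ to $\Sigma$ is
\[
\pm\frac{1}{24\pi^2}\int_MQ(-v,A-v).
\]

Modulo exact forms, we have
\[
Q(-v,A-v)\equiv-Q(0,-v)+Q(0,-\vartheta)+Q(-\vartheta,A-v).
\]
The first term has degree at least three along $\Sigma$, so its integral over $M$ vanishes. The last term equals $Q(0,A_0)$, which is a $5$-form on $M$ and so is zero. Since $-\vartheta$ is flat, the middle term is the closed form $-\frac1{10}\tr\vartheta^5$. As $\Sigma$ is arbitrary, $\Omega$ is closed.

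Now let $\Sigma$ be a closed oriented surface; such surfaces represent all of $H_2(\G^s,\Z)$. Let $E_g$ be the vector bundle over $M\times\Sigma\times S^1$ with clutching function $g$. Then
\[
\frac{1}{2\pi i}\int_\Sigma\Omega
=\pm\frac{1}{3!}\Bigl(\frac{i}{2\pi}\Bigr)^3\int_{M\times\Sigma}\frac{1}{10}\tr\vartheta^5
=\pm\int_{M\times\Sigma\times S^1}\mathrm{ch}_3(E_g).
\]
The manifold $M\times\Sigma\times S^1$ is stably parallelizable. By the Atiyah--Singer theorem, the last integral is the index of a twisted Dirac operator, and hence an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ithm:MF} (b)]
On a manifold with smooth partitions of unity, a closed $i\R$-valued $2$-form with periods in $2\pi i\Z$ is the curvature of a unitary connection on a Hermitian line bundle (Weil and Kostant; see \cite[Chapter 2]{Bry}). By Lemma \ref{lem:periods}, we can choose such a bundle over $\G^s$ with $R=k\Omega$. We apply Proposition \ref{prop:operators}, and let $(\xi,f)$ act on $\cS$ by
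\[
J(\xi)+f(g\cdot A_0).
\]
These operators are essentially skew-adjoint. Since $-\hat\xi(f(g\cdot A_0))=(\xi\cdot f)(g\cdot A_0)$, and
\[
[J(\xi),J(\eta)]=J([\xi,\eta])+kc(\xi,\eta;g\cdot A_0),
\]
they form a representation.

Let $A_0$ run through a sequence $\{A_j\}$ of smooth connections which is dense in $\A$. Take the direct sum of the Hilbert spaces, with the algebraic direct sum of the spaces $\cS$ as domain. The operators remain essentially skew-adjoint.

Suppose that $(\xi,f)$ acts by zero, and fix $g$ in the support of $\mu$. Taking commutators with multiplication operators, we find that $\hat\xi$ annihilates every smooth function at $g$. So $\xi=0$. Then $f(g\cdot A_j)=0$ for all $j$, and $f=0$ by density. Hence the representation is faithful.
\end{proof}

\end{document}
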